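\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\RR}{\mathscr{R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Embedded self-similar shrinkers diffeomorphic to $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every $n\geq 4$, we construct infinitely many non-flat, properly embedded self-similar shrinkers in $\R^{n+1}$ which are diffeomorphic to $\R^n$. Thus Ilmanen's Wiggly Plane Conjecture, proved by Brendle for $n=2$, fails in all these dimensions. The examples in $\R^5$ are asymptotically conical.
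\end{abstract}
\maketitle

\section{Introduction}

A hypersurface $M\subset\R^{n+1}$ with unit normal $\nu$ and mean curvature $H=\operatorname{div}_M\nu$ is a self-similar shrinker if $H=\frac12\langle x,\nu\rangle$. Equivalently, the hypersurfaces $\sqrt{-\tau}\,M$, $\tau<0$, move by mean curvature. By Huisken's monotonicity formula \cite{Huisken}, shrinkers model the singularities of the flow.

Brendle \cite{Brendle} proved that a properly embedded shrinker of genus $0$ in $\R^3$ is a round sphere, a cylinder, or a plane. In particular, a properly embedded shrinker diffeomorphic to $\R^2$ is flat. This was Ilmanen's Wiggly Plane Conjecture \cite{Ilmanen1}. The statement makes sense in every dimension, and we show that it already fails in $\R^5$.

\begin{theorem}
\label{main}
For every sufficiently large integer $q$ there is a smooth, properly embedded, asymptotically conical self-similar shrinker $M_q\subset\R^5$ which is diffeomorphic to $\R^4$. Its second fundamental form satisfies $C^{-1}q\leq\sup|A|\leq Cq$, where $C$ is independent of $q$.
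\end{theorem}

Taking products with $\R^{n-4}$ gives the following.

\begin{theorem}
\label{all.dimensions}
For every $n\geq4$ there are infinitely many pairwise non-congruent, properly embedded self-similar shrinkers in $\R^{n+1}$ which are diffeomorphic to $\R^n$.
\end{theorem}

Together with Brendle's theorem, this decides whether the hyperplane is characterized by its topology in every dimension $n\geq2$ except $n=3$. We do not settle that case, and our construction gives no compact examples.

Under additional hypotheses the hyperplane is rigid in all dimensions. A properly embedded shrinker diffeomorphic to $\R^n$ is flat if it is an entire graph (Ecker and Huisken \cite{EH}, L.~Wang \cite{LWang}), if it is mean convex (Colding and Minicozzi \cite{CM}), or if it is a hypersurface of revolution (Kleene and M\o ller \cite{KM}). Drugan and Kleene \cite{DK} found non-flat immersed shrinkers diffeomorphic to $\R^n$, so the difficulty lies in embeddedness. In another direction, Palasek \cite{Palasek} recently showed that Brendle's uniqueness theorem has no analogue for tori.

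Our proof is a desingularization in the spirit of Kapouleas \cite{Kapouleas}. This method was applied to shrinkers in $\R^3$ by Kapouleas, Kleene, and M\o ller \cite{KKM} and by Nguyen \cite{Nguyen}, and there it produces high genus. Periodic analogues of Scherk's tower in higher dimensions are due to Pacard \cite{Pacard} and to Choe and Hoppe \cite{CH}. Weighted circle actions were used by T.~Wang \cite{TWang} to construct minimal hypersurfaces in $S^4$. We use a twisted tower, which adds no topology.

The idea is visible in the algebraic hypersurface
\[\{(z,t,w)\in\C\times\R\times\C:\ t\,(|w|^2-1)=\delta\re(z\bar w^q)\},\qquad\delta>0.\]
As $\delta\to0$, it converges to the union of a hyperplane and a cylinder $S^1\times\R^3$. For each $w$, the equation defines a plane in $\C\times\R$. So the hypersurface is a vector bundle over $\C$, and is diffeomorphic to $\R^4$.

In Section \ref{sec.N} we replace the cylinder by a nondegenerate shrinker $N\cong S^1\times\R^3$ with a conical end. It belongs to the family described by Ilmanen in \cite{Ilmanen2}. In Section \ref{sec.V} we construct the local model, a minimal hypersurface which looks like Scherk's tower with a screw dislocation. In Section \ref{sec.approx} we insert this model, at scale $1/q$, along the intersection of $N$ with a hyperplane. Section \ref{sec.key} contains the key estimate, a uniform bound for the inverse of the linearized operator. It relies on a symmetry which exchanges the two sides of the hypersurface, and thereby removes the unstable modes of the tower. A continuity argument then gives Theorem \ref{main}.

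\section{A shrinker with a conical end}
\label{sec.N}

We write $x=(z,t,w)\in\C\times\R\times\C$ and put
\[\rho=|z|,\quad r=|w|,\quad p=|(z,t)|,\quad\jx=\sqrt{1+|x|^2},\quad P=\{t=0\}.\]
On an oriented hypersurface, let
\[\HH=H-\tfrac12\langle x,\nu\rangle,\qquad L=\Delta-\tfrac12\langle x,\nabla\,\cdot\,\rangle+|A|^2+\tfrac12.\]
A normal variation with speed $f$ changes $\HH$ at the rate $-Lf$. Ambient derivatives are denoted by $D$.

We call a function \emph{symmetric} if it depends only on $\rho$, $|t|$, and $r$. The \emph{extension of degree $k$} of a function $f$ is $(-\tau)^{k/2}f(x/\sqrt{-\tau})$. We call $f$ \emph{conical of degree $k$} if this extension is smooth up to $\tau=0$, away from $(x,\tau)=(0,0)$. We fix an even cutoff function $\chi:\R\to[0,1]$ which equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$.

\begin{proposition}
\label{N}
There is a smooth radial function $R=R(p)$ on $\C\times\R$, conical of degree $1$ and with $p<2R$, such that $N=\{r=R\}$ is a shrinker with the following property. Every symmetric solution of $L_Nf=0$ with $|f|\leq C\jx$ vanishes.
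\end{proposition}

\textbf{Proof.}
\textit{Step 1: Solutions starting near the origin.} Let $R_a$ solve
\[\frac{R''}{1+R'^2}+\Big(\frac2p-\frac p2\Big)R'-\frac1R+\frac R2=0,\qquad R(0)=a>0,\quad R'(0)=0.\]
Where $R'>0$, put $u=p/r$ and $v=dp/dr$, and let a dot denote $r\frac d{dr}$. The equation becomes
\begin{equation}
\label{ode}
\dot u=v-u,\qquad\dot v=(1+v^2)\Big(\frac2u-v+\frac{r^2}2(v-u)\Big).
\end{equation}
The function $a^{-1}R_a(ap)$ depends smoothly on $a^2$ up to $a=0$. For $a=0$ it solves \eqref{ode} without the term containing $r^2$. For this limit solution, $m=uv$ tends to $3$ as $p\to0$, and
\[\dot m=v^2(3-m)+2-2m,\qquad\dot u=(m-u^2)/u.\]
Hence $1<m\leq3$ and $u\leq\sqrt3$, and the forward orbit is precompact in $\{u,v>0\}$. After division by $1+v^2$, the vector field has negative divergence. By the Poincar\'e--Bendixson theorem, the orbit converges to $(\sqrt2,\sqrt2)$. The eigenvalues there are $\gamma=-2+i\sqrt2$ and $\bar\gamma$.

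Identify $(u-\sqrt2,v-\sqrt2)$ linearly with $Z\in\C$ so that \eqref{ode} reads $\dot Z=\gamma Z+O(|Z|+r^2)|Z|$. Then $Z_*=a\,\partial_aZ$ satisfies $\dot Z_*=\gamma Z_*+O(|Z|+r^2)|Z_*|$. Fix $\Lambda$ large and $r_1$ small. As $a\to0$, the value of $Z$ at $r=\Lambda a$ tends to a small nonzero limit, and $Z_*+\dot Z\to0$ there. The integral of $|Z|+r^2$ against $dr/r$ over $[\Lambda a,r_1]$ is small. We apply Gronwall's inequality to $r^{-\gamma}Z$ and $r^{-\gamma}Z_*$. At $r=r_1$ this gives, for small $a$,
\begin{equation}
\label{spiral}
Z\neq0,\qquad|Z_*+\gamma Z|\leq\tfrac12|Z|,\qquad\lim_{a\to0}Z=0.
\end{equation}
Thus $Z(r_1)$ spirals infinitely often around $0$ as $a\to0$. The same holds for $Z(4)$, since the flow from $r_1$ to $4$ is a local diffeomorphism fixing $0$.

\textit{Step 2: The end.} Put $e=u-\sqrt2$ and $y=r^2(v-u)$. Then
\begin{equation}
\label{ode2}
\dot e=r^{-2}y,\qquad\dot y=y+(1+v^2)\Big(r^2\Big(\frac y2+\frac2u-u\Big)-y\Big).
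\end{equation}
For small $e$ we have $|\frac2u-u|\leq3|e|$. Consider $r\geq4$ and the cone $\mathscr K=\{|y|\leq10|e|\}$. While a solution remains in $\mathscr K$, $e$ changes by a factor of at most $2$. On $\partial\mathscr K\setminus\{0\}$ we have $\dot y/y\geq r^2/5>|\dot e/e|$, so solutions leave $\mathscr K$ transversally.

By Step 1, there are intervals of parameters, arbitrarily close to $0$, along which $(e,y)(4)$ crosses $\mathscr K\cap\{e>0\}$ from one side to the other. Leaving with $y>0$ and leaving with $y<0$ are disjoint open conditions on such an interval. We therefore find $a_j\to0$ whose solutions stay in $\mathscr K$ for all $r\geq4$.

For large $j$, the function $R=R_{a_j}$ is entire and increasing, has bounded slope, and satisfies $p<2R$. Its extension of degree $1$ solves a uniformly parabolic equation on $\{\frac12\leq p\leq2,\ -1\leq\tau<0\}$. By interior estimates, $R$ is conical.

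\textit{Step 3: Nondegeneracy.} Expand $f$ in spherical harmonics in $(z,t)/p$. Only even degrees $k$ occur.

The component of degree $0$ is a multiple of $\partial_aR_a/\sqrt{1+R'^2}$. If it is nonzero, then $e_*=a\,\partial_ae$ is bounded. Put $y_*=a\,\partial_ay$. The pair $(e_*,y_*)$ solves the linearization of \eqref{ode2}. As $e$ and $y$ are uniformly small, a solution of the linearization which leaves $\mathscr K$ stays outside and satisfies $\dot y_*/y_*\geq r^2/5$. Its first component is then unbounded. So $(e_*,y_*)\in\mathscr K$ for all $r\geq4$.

Suppose that this happens for infinitely many $j$. Divide $(e,y)$ and $(e_*,y_*)$ by $|Z(r_1)|$ and pass to a limit. By \eqref{spiral}, we obtain two independent solutions of the linearization at $e=y=0$. Both stay in $\mathscr K$, so both are bounded. This is impossible, because solutions starting outside $\mathscr K$ are unbounded. We fix a large $j$ for which it does not happen.

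For $k\geq2$, the coefficient $f_k(p)$ satisfies $L_Nf_k=k(k+1)p^{-2}f_k$. The rotations which mix $(z,t)$ and $w$ give Jacobi fields with radial part $J=(p+RR')/\sqrt{1+R'^2}>0$. Hence $L_NJ=(2p^{-2}+r^{-2})J$. Let $s$ be arclength on the profile curve and put $\mu=p^2re^{-|x|^2/4}J^2$. Then
\[\frac d{ds}\Big(\mu\frac d{ds}\frac{f_k}J\Big)=\mu\Big(\frac{k(k+1)-2}{p^2}-\frac1{r^2}\Big)\frac{f_k}J.\]
The factor in parentheses on the right is positive, since $p<2r$. Moreover, $f_k/J\to0$ as $p\to0$. If $f_k\not\equiv0$, it follows that $|\frac d{ds}(f_k/J)|\geq c/\mu$ for large $s$. This contradicts the growth assumption. \qed\medskip

\begin{corollary}
\label{solve.N}
If $F$ is a symmetric function on $N$ which is conical of degree $-1$, then $L_Nf=F$ has a symmetric solution which is conical of degree $1$.
\end{corollary}

\textbf{Proof.}
For large $\Lambda$, we have $L_N(\jx-\Lambda/\jx)\leq-1/\jx$ and $\jx^2\geq2\Lambda$ outside a compact set $K$. So symmetric functions on $N\cap\{|x|\leq j\}$ with zero boundary values satisfy
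\[\sup|f|/\jx\leq C\sup\nolimits_K|f|+C\sup\jx|L_Nf|.\]
For large $j$ the first term on the right can be dropped, since otherwise a limit would contradict Proposition \ref{N}. The Dirichlet problems are therefore solvable, and a subsequence of the solutions converges to a solution with $|f|\leq C\jx$. Parabolic interior estimates show that $f$ is conical. \qed

\section{A Scherk tower with a screw dislocation}
\label{sec.V}

In this section we use coordinates $(z,t,\xi,y)\in\C\times\R^3$, and put
\[\zeta=ze^{-iy}=\rho e^{i\theta},\qquad d=|t|+|\xi|.\]
Sets and functions which are invariant under the screw motions $(z,y)\mapsto(e^{i\beta}z,y+\beta)$ will be described in terms of $(\zeta,t,\xi)$. Let $\iota(z,t,\xi,y)=(-\bar z,-t,\xi,-y)$. An invariant function $f$ is called \emph{odd} if $f\circ\iota=-f$. Odd functions vanish on $\Gamma_0=\{t=0,\ \re\zeta=0\}$, which is the product of a helicoid and a line. Scherk's tower, modulo its period, is the minimal surface
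\[S=\{(\theta,t,\xi)\in(\R/2\pi\mathbb Z)\times\R^2:\ \sinh t\sinh\xi=\cos\theta\}.\]
On $S$, the map $\iota$ acts by $(\theta,t,\xi)\mapsto(\pi-\theta,-t,\xi)$. Throughout this section, $O(\cdot)$ includes bounds for derivatives of all orders.

\begin{proposition}
\label{V}
There is a smooth, properly embedded minimal hypersurface $V$ of bounded geometry, invariant under $\iota$ and the screw motions, with the following properties.
\begin{itemize}
\item[(i)] $V$ meets $\{t=0\}$ transversally, exactly along $\Gamma_0$. The part $V^+=V\cap\{t>0\}$ is a graph $\xi=u(\zeta,t)$ over the whole halfspace, and $u$ has the sign of $\re\zeta$.
\item[(ii)] For $t\geq1$ we have $u=O(e^{-t})$. For large $|\xi|$, $V$ is the graph over $\{t=0\}$ of a function which is $O(e^{-|\xi|})$.
\item[(iii)] For large $\rho$, $V$ is the normal graph over $S$ of a function of $\rho$ and the point of $S$ which is $O(\rho^{-2}e^{-3d/4})$.
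\item[(iv)] The Jacobi field $\nu_\xi=\langle\nu,\partial_\xi\rangle$ is positive on $V^+$, and has nonzero gradient along $\Gamma_0$.
\end{itemize}
\end{proposition}

\textbf{Proof.}
We solve a problem of Jenkins--Serrin type \cite{JS} on $\Omega=\{t>0,\ \re\zeta>0\}\subset\R^4$.

\textit{Step 1: Barriers.} Put $\MM(\Phi)=|D\Phi|^2\Delta\Phi-D^2\Phi(D\Phi,D\Phi)$. Let $F=\sinh(at)\sinh(a\xi)$ with $a$ constant, and let $k=k(z,y)$. On $\{F=k\}$, a direct computation gives
\begin{equation}
\label{barrier}
\MM(k-F)=\MM(k)+|DF|^2(\Delta k+a^2k)+2a^2k\big(a^2(1-k^2)-|Dk|^2\big).
\end{equation}
The equation $F=k$ defines $\xi$ as a function on $\Omega$. It is a supersolution of the minimal surface equation if \eqref{barrier} is nonpositive, and a subsolution if \eqref{barrier} is nonnegative. For $k=f(\rho)\cos\theta$ and $\mu=|D\theta|=\sqrt{1+\rho^{-2}}$, we have
\begin{align*}
\Delta k&=(f''+f'/\rho-\mu^2f)\cos\theta,\qquad|Dk|^2=f'^2\cos^2\theta+\mu^2f^2\sin^2\theta,\\
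\MM(k)&=f'^2(f'/\rho-\mu^2f)\cos^3\theta\\
&\quad+\big(\mu^2f^2(f''+f'/\rho)-\mu ff'(\mu f)'-\mu^2ff'^2\big)\sin^2\theta\cos\theta.
\end{align*}

First take $f=f_0=1/\mu$, and write $h=f_0\cos\theta$. Then $f_0'^2=(1-f_0^2)^3$, and the last bracket equals $-2\rho(1+\rho^2)^{-5/2}$. On $\{h>0\}$ we obtain
\begin{equation}
\label{h}
\Delta h\leq-h,\qquad\MM(h)\leq0,\qquad h^2+|Dh|^2\geq1-\tfrac2{3\sqrt3}>\tfrac9{16}.
\end{equation}
So $a=1$ and $k=\frac43h$ give a supersolution.

Next take $a=1$ and $f=1+\rho_1^2/(3\rho^2)$ for $\rho\geq\rho_1$. Then $\Delta k+k\leq0$ and $\MM(k)\leq C\rho^{-2}(f-1)k$, while the last term of \eqref{barrier} is at most $-4(f-1)k$. For large $\rho_1$ this is a supersolution, and it exceeds the first one at $\rho=\rho_1$. Let $\bar u$ be the minimum of the two.

Finally, for large $\rho_0$ and $|\rho-\rho_0|\leq\rho_0/2$, take
\[a^2=1+K\rho_0^{-2},\qquad f=(1-K\rho_0^{-2})\cos^2\big(\pi(\rho-\rho_0)/\rho_0\big).\]
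Then $f''+f'/\rho\geq-C\rho_0^{-2}f$ and $f'^2\leq C\rho_0^{-2}f$, with $C$ independent of $K$. Hence $|\MM(k)|\leq C\rho_0^{-2}k$, $\Delta k+a^2k\geq(K-C)\rho_0^{-2}k$, and $a^2(1-k^2)-|Dk|^2\geq(K-C)\rho_0^{-2}$. For a large fixed $K$, extension by zero gives a subsolution below $\bar u$.

\textit{Step 2: The graph.} Let $u$ be the supremum of all subsolutions on $\Omega$ below $\bar u$. By Perron's method, $u$ is a smooth solution. It is screw invariant, and $0\leq u\leq\bar u$.

Given a point of $\{t=0,\ \re\zeta>0\}$, choose a smooth bounded convex subdomain of $\Omega$ whose boundary is flat near this point. Solve the Dirichlet problem on it with arbitrarily large nonnegative data supported in the flat part (see \cite{GT}, Chapter 16), and extend by zero. These subsolutions show that $u\to\infty$ at the given point. In particular, $u>0$.

Since $u\leq\bar u$, standard boundary estimates show that $u$ is smooth up to $\{t>0,\ \re\zeta=0\}$, where it vanishes. The rule $u(-\bar\zeta,t)=-u(\zeta,t)$ extends $u$ to a $C^1$, hence smooth, solution on $\{t>0\}$. Let $V^+$ be its graph. We use the three barriers, with $\rho_0=\rho$, and the inequality $\sinh(at)\leq e^{(a-1)(1+t)}\sinh t$. They show that, on $V^+$,
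\begin{equation}
\label{squeeze}
|\sinh t\sinh\xi|\leq\tfrac43,\qquad|\sinh t\sinh\xi-\cos\theta|\leq C\rho^{-2}(1+d).
\end{equation}

\textit{Step 3: Regularity.} The graph $V^+$ is calibrated in the convex set $\{t>0\}$, so it is area-minimizing in $\R^5$. As a current, it is the boundary of its subgraph minus the face $\{t=0,\ \re\zeta>0\}$. Its boundary is therefore $\Gamma_0$.

We use the theorem of Hardt and Simon \cite{HS} on area-minimizing currents of codimension one with smooth boundary of multiplicity one. Near a boundary point, such a current is either a smooth hypersurface with boundary, of multiplicity one, or a smooth hypersurface passing through the boundary, with multiplicities $j\geq2$ and $j-1$ on the two sides. Our current has multiplicity one, so the first alternative holds.

At each point of $\Gamma_0$, the composition of $\iota$ with a suitable screw motion fixes the point and acts as $-1$ on the normal plane of $\Gamma_0$. Hence $V=V^+\cup\Gamma_0\cup\iota V^+$ is $C^1$, and therefore smooth. Hopf's lemma, applied to $t$ and to $\nu_\xi$, gives (i) and (iv).

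Any limit of translates of $V^+$ is again area-minimizing with smooth boundary. It is again the boundary of a subset of a halfspace minus a face, so its multiplicity is at most one. It is therefore smooth, and the convergence is smooth by Allard's interior and boundary regularity theorems \cite{Allard1,Allard2}. Thus $V$ has bounded geometry.

By \eqref{squeeze}, the translates of $V$ converge with multiplicity one to $\{t=0\}$ as $|\xi|\to\infty$. They converge to the product of Scherk's tower with $\R^2$ as $\rho\to\infty$ with $d$ bounded. By \eqref{barrier}, the hypersurface $\{(\theta,t,\xi)\in S\}$ has mean curvature $O(\rho^{-2}e^{-d})$. Now (ii) and (iii) follow from \eqref{squeeze} and Schauder estimates. \qed\medskip

\begin{corollary}
\label{chart}
The function $m=\re\zeta/t$ extends smoothly to $V$, and $(m,t,\im\zeta)$ is a diffeomorphism from $V\cap\{y=0\}$ onto $\R^3$.
\end{corollary}

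\textbf{Proof.}
Smoothness follows from (i), and so does the assertion away from $t=0$. Near $\Gamma_0$, the slice has the form $\re\zeta=t\,m(t,\xi,\im\zeta)$. By (iv), $\partial_\xi m\neq0$ at $t=0$. By (i) and (ii), $m\to\pm\infty$ along $\Gamma_0$ as $\xi\to\pm\infty$. \qed\medskip

We need two facts about the operators $L_S=\Delta_S+|A|^2$ and $L_V=\Delta_V+|A|^2$.

\begin{lemma}
\label{solve.S}
For each odd function $E=O(e^{-d/2})$ on $S$, there are a unique number $g$ and a unique odd function $\Psi=O(e^{-d/2})$ such that
\[L_S\big(\Psi+g\,(1-\chi(t))\,t\big)=E.\]
They depend linearly and boundedly on $E$ in the weighted H\"older norms.
\end{lemma}

\textbf{Proof.}
The surface $S$ has four cylindrical ends, and the indicial roots are integers. So $L_S$ is Fredholm on H\"older spaces with weight $e^{-d/2}$. The Gauss map is a conformal diffeomorphism onto $S^2$ minus four points. Hence the bounded Jacobi fields are the components of $\nu$ (cf.\ \cite{MR}). The odd ones are the multiples of $\nu_\xi$, which does not decay. This gives injectivity.

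The cokernel consists of the odd Jacobi fields which are $O(e^{d/2})$. Such a field decays as $|\xi|\to\infty$, since it is odd. It is asymptotic to $c_0+c_1t$ as $t\to\infty$, and Green's formula with $\nu_\xi$ gives $c_1=0$. So the cokernel is spanned by $\nu_\xi$. By Green's formula again, $\int_S\nu_\xi\,L_S((1-\chi(t))t)\neq0$. \qed\medskip

\begin{lemma}
\label{solve.V}
Let $E$ be a smooth odd function on $V$ supported in $\{|(\zeta,t,\xi)|\leq\Lambda\}$. Then $L_V\Psi=E$ has an odd solution with $|\nabla^k\Psi|\leq C_k(1+|t|)^{-k}e^{-|\xi|}$ for all $k\geq0$. The constants depend only on $\Lambda$ and on bounds for $E$ and its derivatives.
\end{lemma}

\textbf{Proof.}
We work on $V^+$ modulo $y\mapsto y+2\pi$. Since $\nu_\xi>0$, the maximum principle holds for $L_V$ on $\{|(\zeta,t,\xi)|<j\}$. Let $\Psi_j=b_j\nu_\xi$ be the solution with zero boundary values, extended by zero. Let $m_j$ be the supremum of $|b_j|$ over $\{|(\zeta,t,\xi)|\leq\Lambda\}$. Then $|b_j|\leq m_j$ everywhere, and
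\[\int\nu_\xi^2|\nabla b_j|^2\leq-\int E\Psi_j\leq Cm_j.\]
The region $\{t\geq1\}$ is bi-Lipschitz to $\R^2\times[1,\infty)\times S^1$, and $\nu_\xi\geq c$ there. Hardy's inequality in dimension three gives $\int_{\{t\geq1\}}b_j^2/(\rho^2+t^2)\leq Cm_j$.

Suppose that $m_j\to\infty$, where we allow $E$ to vary in a bounded family. After odd reflection, a subsequence of $\Psi_j/m_j$ converges locally smoothly to a Jacobi field. The limit vanishes for $t\geq1$, and hence everywhere. By (iv), $b_j/m_j\to0$ locally uniformly up to $\Gamma_0$, contrary to the definition of $m_j$.

So $m_j$ is bounded, and we obtain a solution with $|\Psi|\leq C|\nu_\xi|$. The remaining bounds follow from (ii) and interior estimates at scale $1+|t|$. \qed

\section{The approximate solution}
\label{sec.approx}

We return to the coordinates $(z,t,w)$. Let $q$ be a large integer and $\e=1/q$. We impose the symmetries
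\[(z,t,w)\mapsto(e^{iq\beta}z,t,e^{i\beta}w),\qquad\iota(z,t,w)=(-\bar z,-t,\bar w).\]
A function is now called \emph{odd} if it is invariant under the circle action and changes sign under $\iota$. Odd functions vanish on $\Gamma=\{t=0,\ \re(z\bar w^q)=0\}$. For $w\neq0$, put $\zeta=z(\bar w/r)^q=\rho e^{i\theta}$.

Let $v(z,t)$ be symmetric and conical of degree $1$. It will be chosen later, independently of $q$. Put $R_\e=R+\e v$, $N_\e=\{r=R_\e\}$, $\lambda=\e R_\e$, and
\[\hat\zeta=\frac\zeta\lambda,\qquad\hat t=\frac t\lambda,\qquad\hat\xi=\frac{r-R_\e}{\lambda\sqrt{1+|DR_\e|^2}}.\]
We write $\hat x=(\hat\zeta,\hat t,\hat\xi)$, $\hat\rho=|\hat\zeta|$, and $\hat d=|\hat t|+|\hat\xi|$. By Proposition \ref{V}, the set $\{\hat x\in V,\ |r-R_\e|\leq R_\e/2\}$ consists of three overlapping parts.
\begin{itemize}
\item In the \emph{core}, $\hat d$ is bounded. Dilate by $1/\lambda$ and let $q\to\infty$. The core converges smoothly to a piece of $V$ if $\hat\rho$ stays bounded, and to a piece of Scherk's tower times $\R^2$ if $\hat\rho\to\infty$. In the second case the tower lies in the span of $\partial_t$, $\nu_N$, and $(0,0,iw)$.
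\item In the \emph{vertical part}, $|\hat t|\geq1$. This is a graph over $N_\e$ of height at most $C\lambda e^{-|\hat t|}$.
\item In the \emph{horizontal part}, $|\hat\xi|$ is large. This is a graph over $P$ of height at most $C\lambda e^{-|\hat\xi|}$.
\end{itemize}
We multiply the last height function by $\chi(4(r-R_\e)/R_\e)$ and continue by $P$. The result is a smooth, properly embedded, invariant hypersurface $\Sigma\supset\Gamma$. We orient $N$, and the vertical part of $\Sigma$ in $\{t>0\}$, towards increasing $r$. The map $\iota$ reverses the normal $\nu_\Sigma$. Functions transplanted from $S$ to $\Sigma$ will be multiplied by the same cutoff function. All errors caused by this cutoff are exponentially small in $q$.

\begin{lemma}
\label{topology}
$\Sigma$ is diffeomorphic to $\R^4$.
\end{lemma}

\textbf{Proof.}
The flat piece $\Sigma_0=\{t=0,\ r\leq R_\e/2\}$ is diffeomorphic to the product of $\C$ with a closed disk. The circle action identifies the closure of $\Sigma\setminus\Sigma_0$ with $W\times S^1$, where $W$ is its slice $\{w>0\}$. We show that $W$ is a closed halfspace. It follows that $\Sigma$ is $\Sigma_0$ with an open collar attached, which proves the lemma.

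Consider the slice without the cutoff, $W'=\{(\zeta,t,r)\in\C\times\R\times\R:\hat x\in V\}$. By Corollary \ref{chart}, $V$ is a graph $\xi=U(m,t,\im\zeta)$, with $\partial_mU\neq0$ at $t=0$. Since $\re\hat\zeta/\hat t=\re\zeta/t$, the functions $(m,t,\im\zeta)$ also identify $W'$ with $\R^3$.

The manifold $W$ is diffeomorphic to the complement in $W'$ of the horizontal sheet over $\{r<R_\e/2\}$. This sheet lies in $\{m<0\}$, where we use the coordinates $\zeta\in\C$ and $b=-1/m\in(0,\infty)$. By (i) and (ii) of Proposition \ref{V}, its boundary is a graph $t=-b_0(\zeta)\re\zeta$, with $b_0$ smooth and $0<b_0\leq1$. So the sheet is $\{0<b<b_0(\zeta)\}$. Choose a fibrewise diffeomorphism which sends $b_0(\zeta)$ to $1$ and is the identity for $b\geq2$. It extends by the identity to $\R^3$, and identifies $W$ with $\{m\geq-1\}$. \qed\medskip

On $\Sigma$ we use the weights
\[T=t/\jx,\qquad\sigma=\e+|T|,\qquad\omega=1+\e/\sigma^2,\qquad\kappa=\e+e^{-|\hat\xi|/4}.\]
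The product $\e\kappa\omega$ is comparable to $\e+e^{-|\hat\xi|/4}(1+\hat t^2)^{-1}$.

To obtain estimates which are uniform along the end, we consider the moving hypersurfaces $\sqrt{-\tau}\,\Sigma$. The extension of $\HH$ of degree $-1$ is the sum of their mean curvature and their normal velocity. Near $N$, the functions $\e z/\lambda$, $\e\hat t$, $\e\hat\xi$ are conical of degree $0$, and $\theta$ is scale invariant. After a parabolic dilation, every local estimate can therefore be checked at a point of the compact set $\{|x|^2-\tau=1,\ \tau\leq0\}$.

In particular, let $x\in\Sigma$ and $\ell=c\,\sigma(x)\jx$, with $c>0$ small and fixed. Dilate the family $\sqrt{-\tau}\,\Sigma\cap B_\ell(x)$, $-1-\ell^2\leq\tau\leq-1$, parabolically by $1/\ell$. The result is a single graph with uniformly bounded derivatives. Let $|f|_j(x)$ be the parabolic $C^{j,1/2}$ norm of the extension of $f$ on this graph; the values of $f$ are not rescaled. We extend displacements with degree $1$, curvatures with degree $-1$, and scale-free quantities with degree $0$. In this section, $f=O(F)$ means that $|f|_j\leq C_jF$ for all $j$, with constants which may depend on $v$ but not on $q$. Put
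\[\RR=\big((1+\hat\rho)^{-1}+\e\big)e^{-\hat d/3}+\e^{3/2}\kappa\omega,\]
and fix $\rho_*$ so large that (iii) of Proposition \ref{V} applies for $\rho\geq\rho_*$.

\begin{lemma}
\label{expansion}
Let $f=v/\sqrt{1+R'^2}$. There is a family of odd functions $E(p,\cdot)$ on $S$, independent of $v$ and $q$, such that
\[R_\e\HH(\Sigma)=(1-\chi(\hat\rho/\rho_*))\,E-\e\sgn(t)(1-\chi(\hat t))\,R\,L_Nf+O(\RR).\]
Here $E$ is evaluated at the point of $S$ nearest to $(\theta,\hat t,\hat\xi)$. The family is conical of degree $0$ in $(z,t)$, and it decays like $e^{-d/2}$ with all derivatives.
\end{lemma}

\textbf{Proof.}
For the moving level sets of a function $\Phi$, we have
\[\HH=\frac{(\Delta-\partial_\tau)\Phi}{|D\Phi|}-\frac{\langle D\Phi,D|D\Phi|^2\rangle}{2|D\Phi|^3}.\]
Let $\Phi$ be a function of the variables $y_i\in\{\hat\rho,\theta,\hat t,\hat\xi\}$. By the chain rule, $\lambda\HH$ is a universal expression $Q(\Phi)$ in the $2$-jet of $\Phi$ and the coefficients
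\[\lambda^2\langle Dy_i,Dy_j\rangle,\qquad\lambda^2(\Delta-\partial_\tau)y_i,\qquad\lambda^4\big\langle Dy_k,D\langle Dy_i,Dy_j\rangle\big\rangle.\]
Let $Q_0$ be the mean curvature operator in the coordinates of Section \ref{sec.V}. We compare the coefficients of $Q$ and $Q_0$ for $\hat\rho\geq\rho_*$.

The function $\theta$ is harmonic and independent of $\tau$. Its gradient is orthogonal to the other three, and $\lambda^2|D\theta|^2=\hat\rho^{-2}+R_\e^2/r^2$. The vectors $\lambda D\hat t$ and $\lambda D\hat\xi$ are orthonormal along $N_\e\cap P$. Hence the coefficients which involve only $\theta,\hat t,\hat\xi$ differ from those of $Q_0$ by
\begin{equation}
\label{coeff}
\e\,(a_0+a_1\hat t+a_2\hat\xi+a_3\hat\rho^{-2}).
\end{equation}
The $a_i$ are conical of degree $0$ and smooth in $\e$, and they are independent of $v$ at $\e=0$. The coefficients which involve $\hat\rho$ differ by at most $C\e(1+\hat\rho+\hat d)$, because $|\partial_\rho R_\e|\leq C\rho/\jx$.

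By (iii), $V$ has a defining function $\Phi$ which differs from the signed distance $\Phi_S$ to $S$ by at most $C\rho^{-2}e^{-3d/4}$, with all derivatives. Since $Q_0(\Phi)=0$ on $V$, we obtain
\[Q(\Phi)=(Q-Q_0)(\Phi_S)+O(\e\hat\rho^{-1}e^{-\hat d/3}).\]
On the horizontal ends, $\Phi_S$ agrees with $\pm\hat t$ up to terms of order $e^{-\hat d}$, and $\HH(P)=0$. On the vertical ends, it agrees with $\sgn(t)\,\hat\xi$ to the same order, and $\HH(N_\e)=-\e L_Nf+O(\e^2/\jx)$. Subtract $\sgn(t)(1-\chi(\hat t))\lambda\HH(N_\e)$. Every remaining term then contains a factor $\e$ and a factor which decays like $e^{-\hat d}$, up to powers of $\hat d$. Expand to first order in the differences \eqref{coeff}, drop $a_3$, and freeze the other $a_i$ at $\e=0$ and on $N\cap P$. This defines $\e E$, with an error $O(\e\RR)$.

For $\hat\rho\leq2\rho_*$, we use the Cartesian variables $(z/\lambda,\hat t,\hat\xi,q\arg w)$ instead. All coefficients then differ from the Euclidean ones by at most $C\e(1+\hat d)$. The same subtraction leaves an error $O(\e\RR)$. \qed\medskip

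\begin{proposition}
\label{approx}
Given $\eta>0$, we can choose $v$ so that the following holds for all large $q$. There is an odd function $\varphi_0=O(\e\sigma\kappa\jx)$ on $\Sigma$ such that the value $\EE$ of $\HH$ on its normal graph satisfies
\[|\EE|_2\leq\eta\,\e\kappa\omega/\jx.\]
The constants in the bound for $\varphi_0$ may depend on $\eta$.
\end{proposition}

\textbf{Proof.}
For any function $\varphi_0$ of the stated size, we have
\[\EE=\HH(\Sigma)-L\varphi_0+O\big(\e^2\kappa^2/(\sigma\jx)\big).\]
Since $\omega\geq2\sqrt\e/\sigma$, the last term is $O(\e^{3/2}\kappa\omega/\jx)$ and may be ignored.

Apply Lemma \ref{solve.S} to $E(p,\cdot)$ to obtain $g(p)$ and $\Psi(p,\cdot)$, and put
\[\varphi_1=\e(1-\chi(\hat t))\,g\,t+\e^2R_\e(1-\chi(\hat\rho/\rho_*))\,\Psi.\]
For $\hat\rho\geq2\rho_*$, this equals $\e^2R_\e(\Psi+g(1-\chi(\hat t))\hat t)$. On such functions, $\lambda^2L$ acts as $L_S$, up to coefficients bounded by $C(\e(1+\hat d)+\hat\rho^{-1})$. This follows from \eqref{coeff} and (iii). On the vertical part we split off $L_{N_\e}(\e gt)$, and the rest decays exponentially in $\hat t$. Thus
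\[R_\e L\varphi_1=(1-\chi(\hat\rho/\rho_*))\,E+\e(1-\chi(\hat t))\,R\,L_N(gt)+O(\RR).\]

We have $L_N(gt)=t\,g_1$, where $g_1$ is symmetric, conical of degree $-2$, and independent of $v$. For small $\eta'>0$, we use Corollary \ref{solve.N} to choose $f$, and hence $v$, so that
\[L_Nf=-(1-\chi(T/\eta'))\,|t|\,g_1.\]
By Lemma \ref{expansion}, the function $F=R_\e(\HH(\Sigma)-L\varphi_1)$ satisfies
\[F=-\e(1-\chi(\hat t))\,\chi(T/\eta')\,R\,t\,g_1+O(\RR).\]
The first term has norm at most $C\eta'\e\kappa\omega$, with $C$ independent of $\eta'$. For large $\Lambda$ and $q$, the same holds for the second term on $\{|\hat x|\geq\Lambda\}$.

It remains to remove $\chi(|\hat x|/\Lambda)F$. Regard this as a function on $V$. Its derivatives are bounded independently of $q$. Let $\Psi'$ be the solution given by Lemma \ref{solve.V}, and put
\[\varphi_2=\e^2R_\e\,\chi(\e^{3/4}|\hat x|)\,\Psi'.\]
On its support we use the variables $(z/\lambda,\hat t,\hat\xi,q\arg w)$. In these, the metric $\lambda^{-2}|dx|^2$ is within $C\e^{1/4}$ of the Euclidean metric. Its derivatives, and the coefficients coming from $\partial_\tau$, are bounded by $C\e$. The terms in which the cutoff function is differentiated are bounded by
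\[C\big(\e^{3/4}(1+|\hat t|)^{-1}+\e^{3/2}\big)e^{-|\hat\xi|}\leq C\e^{1/4}\big((1+|\hat t|)^{-2}+\e\big)e^{-|\hat\xi|}.\]
Hence $R_\e L\varphi_2=\chi(|\hat x|/\Lambda)F+O(\e^{5/4}\kappa\omega)$. For small $\eta'$, the function $\varphi_0=\varphi_1+\varphi_2$ has the required properties. \qed

\section{The key estimate}
\label{sec.key}

On odd functions on $\Sigma$, we use the norms
\[\|\varphi\|=\sup\frac{|\varphi|_2}{\kappa\jx},\qquad\|F\|_*=\sup\frac{\jx|F|_0}{\kappa\omega}.\]
Let $\PP(\varphi)$ be the value of $\HH$ on the normal graph of $\varphi_0+\varphi$. For fixed $q$, this is a smooth map between the corresponding Banach spaces, defined when $\|\varphi\|/\e$ is small. We call $\varphi$ \emph{admissible} if
\[\|\varphi\|\leq\eta_0\e\qquad\text{and}\qquad\PP(\varphi)=s\EE\ \text{ for some }s\in[0,1].\]

\begin{proposition}
\label{key}
There are constants $\eta_0>0$ and $C_*$ with the following property. If $\eta\leq\eta_0$, if $q$ is large depending on $\eta$, and if $\varphi$ is admissible, then $D\PP(\varphi)$ is invertible and $\|\psi\|\leq C_*\|D\PP(\varphi)\psi\|_*$.
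\end{proposition}

In this section, constants are independent of $\eta$, $\eta_0$, and $q$. The constants in the bound for $\varphi_0$ are absorbed by increasing $q$.

Let $\varphi$ be admissible, and let $M$ be the graph of $\varphi_0+\varphi$. By elliptic regularity, $M$ is smooth. We transfer $\sigma$, $\omega$, $\kappa$, and the division into three parts from $\Sigma$ to $M$. We have $M\setminus\Gamma=M^+\cup\iota M^+$, where $M^+$ corresponds to $V^+$. On the horizontal part, $M^+$ is given by $(r-R)\re\zeta>0$. The linearization is
\[D\PP(\varphi)\psi=-\LL(\langle\nu_\Sigma,\nu\rangle\psi),\qquad\LL=L-\frac{\langle\nu_\Sigma,\nabla\HH\rangle}{\langle\nu_\Sigma,\nu\rangle}.\]
Admissibility and Proposition \ref{approx} give
\begin{equation}
\label{geometry}
\begin{gathered}
|\nu-\nu_\Sigma|\leq C\eta_0\kappa,\qquad\jx|A|\leq C\kappa\omega,\\
\jx|\HH|+\sigma\jx^2|\nabla\HH|\leq C\eta_0\,\e\kappa\omega.
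\end{gathered}
\end{equation}
On the horizontal part, $\nu$ is within $C\kappa$ of $\pm\partial_t$.

Let $e_i$ be an orthonormal frame on $M$. An ambient function $F$ satisfies
\begin{equation}
\label{function}
\Delta F-\tfrac12\langle x,\nabla F\rangle=\sum_iD^2F(e_i,e_i)-\tfrac12\langle x,DF\rangle-\HH\,D_\nu F.
\end{equation}
Differentiating $\HH$ along the flow of an ambient vector field $Y$ gives
\begin{equation}
\label{field}
\begin{split}
L\langle Y,\nu\rangle&=2\sum_{i,j}A_{ij}\langle D_{e_i}Y,e_j\rangle+\Big\langle\sum_iD^2Y(e_i,e_i)-\tfrac12D_xY+\tfrac12Y,\ \nu\Big\rangle\\
&\quad-\HH\langle D_\nu Y,\nu\rangle+\langle Y,\nabla\HH\rangle.
\end{split}
\end{equation}

By a \emph{test function} we mean an odd $C^2$ function $\psi$ of one of two kinds. Either it is defined on $M$ and $\psi/\jx$ is bounded, or it is defined on $M\cap\{|x|\leq j\}$ for some $j\geq q$ and vanishes on the boundary. Put $[\psi]=\sup\jx|\LL\psi|/\omega$.

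\begin{lemma}
\label{maximum}
There are constants $\delta,\Lambda,C$ such that, for small $\eta_0$, every test function satisfies
\[|\psi|\leq C\big([\psi]+\sup\nolimits_K|\psi|\big)\kappa\jx,\qquad K=M\cap\{T\geq\delta,\ |x|^2\leq\Lambda\}.\]
\end{lemma}

\textbf{Proof.}
We construct a positive supersolution on $M^+$. We will multiply by the functions
\[f=\jx\qquad\text{and}\qquad f=f_\mu=\frac{\Lambda+2|x|^2}{\Lambda+|x|^2}+\mu\jx\quad(\Lambda\geq1,\ \mu>0).\]
They satisfy $\langle x,Df\rangle\geq0$. By \eqref{function}, there is a constant $C_0$, independent of $\Lambda$ and $\mu$, such that
\begin{equation}
\label{product}
\LL(fB)\leq f\LL^+B-\tfrac12\langle x,Df\rangle B,\qquad\LL^+B:=\LL B+C_0\Big(\frac{|\nabla B|}{\jx}+\frac{|B|}{\jx^2}\Big).
\end{equation}
The operator $\LL^+$ is subadditive.

\textit{Step 1: A strict supersolution near $P$.} Let $G(s)=\int_0^s\arctan$. Let $\vartheta$ be a smooth nondecreasing function on $\R$ with $\vartheta(-s)=-\vartheta(s)$ and $\vartheta=1$ on $[1,\infty)$. Consider the ambient functions
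\[h=\frac{\re\zeta}{\sqrt{\rho^2+\e^2r^2}},\qquad Z=\chi(T/\e)\big(1+h\,\vartheta(\hat\xi)-\tfrac14h^2\big).\]
The function $h$ is scale invariant and independent of $t$. It is the function in \eqref{h} at scale $\e r$, and $\e r|Dh|+\e^2r^2|D^2h|\leq C$. The derivatives in $r$ contribute at most $C\e^2$ to $\e^2r^2\Delta_Ph$. So \eqref{h} gives
\[\e^2r^2\Delta_P(|h|-\tfrac14h^2)\leq-\tfrac14\qquad\text{where }h\neq0.\]
Fix $\xi_0$ large, and let $\mathscr W$ be the subset $\{|\hat\xi|\geq\xi_0\}$ of the horizontal part of $M^+$. There $Z=1+|h|-\frac14h^2$ and $\kappa$ is small. By \eqref{geometry} and \eqref{function},
\[\jx\LL^+(\e\jx Z)\leq-\frac{\jx^2}{8\e r^2}\leq-\frac1{8\e}\qquad\text{on }\mathscr W.\]
On $M^+\setminus\mathscr W$ the left side is at most $C/\e$, and it vanishes for $|T|\geq2\e$.

We next apply \eqref{function} to $-G$ and $-T^2$. The terms containing $|A|^2$ have a favorable sign, so
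\begin{align*}
\jx\LL^+\big(-\e\jx G(T/\e)\big)&\leq-\frac{\e\jx^2|\nabla T|^2}{\e^2+T^2}+C,\\
\jx\LL^+\big(-\jx T^2\big)&\leq-2\jx^2|\nabla T|^2+C|T|.
\end{align*}
The function $t$ has no critical points on $V$, by (i) and (iv), and none on $S$. Moreover, $N$ meets $P$ orthogonally. Hence $\jx|\nabla T|\geq c$ on $(M^+\setminus\mathscr W)\cap\{T\leq\delta_0\}$, if $\delta_0$ and $\eta_0$ are small.

Choose $a$ large, then $a'$ large, and then $\delta_0$ small. The function
\[B_1=\jx\big(\e Z-a\,\e\,G(T/\e)-a'T^2\big)\]
satisfies $\LL^+B_1\leq-c\,\omega/\jx$ and $|B_1|\leq C\sigma\jx$ on $M^+\cap\{T\leq\delta_0\}$. By (i), $h\,\vartheta(\hat\xi)\geq-C\eta_0$ on $M^+\cap\{|T|\leq\e\}$. So there is $s_0>0$ such that $B_1\geq\frac12\e\jx$ on $\Theta=M^+\cap\{|T|\leq s_0\e\}$.

\textit{Step 2: Positivity.} Let $Y=(0,0,w)$ and $J=\langle Y,\nu\rangle$. By \eqref{geometry} and \eqref{field}, we have $\LL^+J\leq C\omega/\jx$ and $|J|\leq C\kappa\jx$. The flow of $Y$ preserves $\Gamma$, so $J=0$ on $\Gamma$. By Proposition \ref{V}, $J\geq c\jx$ on $M^+\setminus\Theta$ if $\eta_0$ is small.

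Choose $b$ so large that $\LL^+(J+bB_1)\leq-\omega/\jx$ for $T\leq\delta_0$. Then choose $\delta<\delta_0/2$ so small that $4b|B_1|\leq J$ on $(M^+\setminus\Theta)\cap\{T\leq2\delta\}$.

On $\Theta$, the quotient $(J+bB_1)/(\jx B_1)$ tends to $0$ at infinity and has nonnegative lower limits at the boundary. Its numerator and its denominator are strict supersolutions, the latter by \eqref{product}. So it has no negative minimum, and $J+bB_1\geq0$ on $\Theta$.

It follows that $B=J+2b\,\chi(T/\delta)B_1$ satisfies $c\,\e\jx\leq B\leq C\kappa\jx$ on $M^+$. For $T\leq\delta$ we have $\LL^+B\leq-\omega/\jx$. For $T\geq\delta$ we have $B\geq c\jx$ and $\LL^+B\leq C/\jx$.

\textit{Step 3: The end.} For $|x|^2\geq\Lambda$ we have $\langle x,Df_\mu\rangle\geq\Lambda f_\mu/(4\jx^2)$. If $\Lambda$ is large, \eqref{product} gives $\LL(f_\mu B)\leq-\omega/\jx$ on $M^+\setminus K$. The quotient $\psi/(f_\mu B)$ tends to $0$ at $\Gamma$ and at infinity. We apply the maximum principle to it and let $\mu\to0$. \qed\medskip

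\begin{lemma}
\label{compactness}
If $\eta_0$ is small and $q$ is large depending on $\eta$, then every test function satisfies $\sup_K|\psi|\leq C[\psi]$.
\end{lemma}

\textbf{Proof.}
Suppose not. Then there is a sequence of examples with $\eta_0\to0$, with $q\to\infty$ as fast as we please, and with $\sup_K|\psi|=1$ and $[\psi]\to0$. By Lemma \ref{maximum}, $|\psi|\leq C\kappa\jx$.

On compact subsets of $\{t>0\}$, $M$ converges to $N$ in $C^2$. A subsequence of the functions $\psi$ converges there in $C^1$ to a nonzero solution of $L_N\psi_\infty=0$ with $|\psi_\infty|\leq C\jx$. The circles $\{(e^{iq\beta},e^{i\beta})\}$ become dense in the torus. So the extension of $\psi_\infty$ to $N$ which is even in $t$ is symmetric. We claim that it is a weak solution across $X=N\cap P$. It is then smooth, and this contradicts Proposition \ref{N}.

By averaging, it suffices to test against symmetric functions $f\in C_c^\infty(N)$. We choose a compactly supported vector field $Y$, invariant under $O(2)\times O(1)\times O(2)$, with $\langle Y,\nu_N\rangle=f$ on $N$ and with the following property:
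\begin{itemize}
\item[($*$)] Along $X$, the quadratic form $e\mapsto\langle D_eY,e\rangle$ is a multiple of $|e|^2$ on the span of $\partial_t$, $\nu_N$, and $(0,0,iw)$. Along $X\cap\{z=0\}$, this holds on all of $\R^5$.
\end{itemize}
To find $Y$, start with any invariant extension of $f\nu_N$. By symmetry, the form is diagonal on these three vectors, and at $z=0$ the $z$-plane is an eigenspace. Adding a multiple of the part of $(z,0,0)$ tangent to $N$ adjusts the eigenvalue on the $z$-plane. Adding variable multiples of $(r-R)\nu_N$ and of the tangential part of $t\,\partial_t$ then adjusts the entries for $\nu_N$ and $\partial_t$. None of these changes the normal component on $N$.

Green's formula gives
\[\int_Me^{-\frac{|x|^2}4}\,\psi\,L\langle Y,\nu\rangle=\int_Me^{-\frac{|x|^2}4}\,\langle Y,\nu\rangle\,L\psi.\]
Since $Y$ is tangent to $P$, we have $|\langle Y,\nu\rangle|\leq C\kappa$. By \eqref{geometry}, $|L\psi|\leq o(1)\,\omega$ on the support of $Y$. The integral of $\kappa\omega$ over this set is bounded. So the right side tends to $0$.

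By \eqref{field}, the integrand on the left is bounded by $C\kappa^2\omega$. Fix $k$ large and $\delta'$ small. The horizontal part with $|\hat\xi|\geq k$ contributes at most $C(\e+e^{-k/2})$. The vertical part with $|\hat t|\geq k$ and $|T|\leq\delta'$ contributes at most $C(k^{-1}+\delta')$.

The core $\{|\hat t|,|\hat\xi|\leq k\}$ meets the support of $Y$ in a set of volume at most $C(k)\,\e$. On this set, every limit of $\e A$ is trace-free. If $\hat\rho\to\infty$, the limit is supported on the span in ($*$). If $\hat\rho$ stays bounded, the base point tends to $X\cap\{z=0\}$. In both cases, ($*$) shows that $\e\sum A_{ij}\langle D_{e_i}Y,e_j\rangle\to0$. By \eqref{geometry} and \eqref{field}, $\e L\langle Y,\nu\rangle\to0$ uniformly on the core. So the core contributes $o(1)$.

On $\{T\geq\delta'\}$, the function $L\langle Y,\nu\rangle$ converges uniformly to $L_Nf$. By symmetry, $\{T\leq-\delta'\}$ gives the same contribution. Letting $k\to\infty$ and $\delta'\to0$, we obtain $\int_Ne^{-|x|^2/4}\psi_\infty L_Nf=0$, as claimed. \qed\medskip

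\textbf{Proof of Proposition \ref{key}.}
By the two lemmas, every test function satisfies $|\psi|\leq C[\psi]\kappa\jx$. Hence $D\PP(\varphi)$ is injective.

Let $F$ be odd with $\|F\|_*<\infty$, and let $j\geq q$ be a regular value of $|x|$ on $M$. By the Fredholm alternative, $\LL\psi=-F$ has an odd solution on $M\cap\{|x|\leq j\}$ with zero boundary values. Let $j\to\infty$ and divide by $\langle\nu_\Sigma,\nu\rangle$. This gives an odd solution of $D\PP(\varphi)\psi=F$ with $|\psi|\leq C\|F\|_*\kappa\jx$.

On the dilated graphs which define our norms, the extension of $\psi$ solves a uniformly parabolic equation whose coefficients are bounded in the H\"older norm. The right side has norm at most $C\sigma^2\jx^2|F|_0\leq C\|F\|_*\kappa\jx$, because $\sigma^2\omega\leq C$. The parabolic Schauder estimates give $\|\psi\|\leq C_*\|F\|_*$. \qed

\section{Proof of Theorems \ref{main} and \ref{all.dimensions}}

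Let $\eta_0$ and $C_*$ be as in Proposition \ref{key}. By Proposition \ref{approx}, we can fix $\eta\leq\eta_0$ such that $C_*\|\EE\|_*\leq\frac12\eta_0\e$ for all large $q$.

We have $\PP(0)=\EE$. By the implicit function theorem, there is a curve of solutions of $\PP(\varphi^s)=s\EE$ with $\varphi^1=0$, defined for $s\leq1$ close to $1$. As long as $\varphi^s$ is admissible, Proposition \ref{key} gives
\[\Big\|\frac d{ds}\varphi^s\Big\|\leq C_*\|\EE\|_*\leq\tfrac12\eta_0\e.\]
So the curve stays in the ball of radius $\frac12\eta_0\e$ for $s\geq0$. It has an admissible limit at the endpoint of any interval of existence, and therefore extends to $s=0$. Let $M_q$ be the normal graph of $\varphi_0+\varphi^0$ over $\Sigma$. It is a smooth self-similar shrinker.

At scale $\sigma\jx$, the hypersurface $\Sigma$ is locally a single graph of bounded geometry, and $\varphi_0+\varphi^0$ is small in $C^2$. Hence $M_q$ is properly embedded and diffeomorphic to $\Sigma$. By Lemma \ref{topology}, it is diffeomorphic to $\R^4$.

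The bound $|A|\leq Cq$ is contained in \eqref{geometry}. Near $N\cap\{z=t=0\}$, the dilation of $M_q$ by $1/\lambda$ is close in $C^2$ to a non-flat piece of $V$. So $\sup|A|\geq q/C$.

Our parabolic estimates hold up to $\tau=0$. Thus $\sqrt{-\tau}\,M_q$ converges to an embedded cone in $C^2_{loc}(\R^5\setminus\{0\})$ as $\tau\to0$. The convergence is smooth by parabolic regularity. This proves Theorem \ref{main}.

For $n\geq4$, the product $M_q\times\R^{n-4}$ is a properly embedded shrinker diffeomorphic to $\R^n$. The supremum of $|A|$ is finite for each $q$ and tends to infinity with $q$, so infinitely many of these products are pairwise non-congruent. This proves Theorem \ref{all.dimensions}.

\end{document}
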